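# Random graph matching in nearly linear time, at and below Otter's threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We recover the hidden vertex correspondence between two correlated random graphs with $m$ edges in time $m\,\mathrm{polylog}\,n$. The algorithm needs no seeds and works at every density from the information-theoretic threshold up to constant edge probability. For Erdős–Rényi graphs it succeeds whenever the squared correlation exceeds Otter's constant $\alpha_1\approx0.338$. For block models with $k$ hidden communities it succeeds above a smaller constant $\alpha_k\le 1/(ek)$, where $\alpha_2\approx0.177$. This disproves a conjecture of Chai and Rácz. In the same correlation range, we obtain polynomial-time exact community recovery from two correlated graphs down to its information-theoretic threshold.

## 1. Introduction

### 1.1 Model and results

Fix $k\ge1$, a probability vector $\nu$ with $k$ positive entries, a symmetric matrix $Q\in(0,1]^{k\times k}$ with distinct rows, and constants $\rho,c_0>0$. Let
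$$c_0\frac{\log n}{n}\le q\le 1-c_0,\qquad \lambda=nq,\qquad p_{ab}=qQ_{ab}.$$
Draw labels $\sigma(u)\sim\nu$ independently for $u\in[n]$, and let $\pi$ be an unknown permutation.

Given the labels, the graphs $A,B$ are generated independently over pairs $\{u,v\}$. If $u,v$ have labels $a,b$, then $A_{uv}$ and $B_{\pi(u)\pi(v)}$ are Bernoulli$(p_{ab})$ variables with correlation $\rho_{ab}\ge\rho$. Let $r_{ab}$ be the probability that both equal 1.

The case $k=1$ is the correlated Erdős–Rényi model. Subsampling a sparse parent graph twice, keeping each edge with probability $s$, gives $\rho_{ab}=s-o(1)$. We write "whp" for "with probability $1-o(1)$". Whp the graphs have $m=\Theta(n\lambda)$ edges.

Let $N_k(K)$ be the number of isomorphism classes of rooted trees with $K$ edges whose non-root vertices have colors in $[k]$. The classical Pólya–Otter analysis [O, HRS] gives
$$N_k(K)=\alpha_k^{-K+o(K)},$$
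where $\alpha_k$ is the radius of convergence of $R(x)=kx\exp\sum_{j\ge1}R(x^j)/j$. Numerically, $\alpha_1\approx0.338$, $\alpha_2\approx0.177$ and $\alpha_3\approx0.120$. Cayley's formula gives $N_k(K)\ge k^K(K+1)^{K-1}/K!$, so $\alpha_k\le1/(ek)$.

**Theorem 1.** *Suppose $\rho^2>\alpha_k$. There are constants $C_*=C_*(k,\rho)$ and $c>0$ and a randomized algorithm with the following properties. It is given $A,B$ and $(k,\nu,Q,q,\rho,c_0)$, but no labels and no seeds. Whp it performs $O(m\log^{C_*}n)$ arithmetic operations and outputs a map $\hat\pi$ such that:*

*(a) $\hat\pi(u)=\pi(u)$ for all but $n^{1-c}$ vertices;*

*(b) $\hat\pi=\pi$, provided that for some fixed $\delta>0$*
$$\min_a\ n\sum_b\nu_b r_{ab}\ge(1+\delta)\log n.\tag{1}$$

Condition (1) is the threshold at which the intersection of the aligned graphs has no isolated vertex. It is known to be information-theoretically sharp for Erdős–Rényi graphs and for two symmetric communities; see [CK, RS].

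**Theorem 2.** *Let the parent graph have two symmetric communities and edge probabilities $a\log n/n$ and $b\log n/n$, where $a\ne b$ are positive constants. Subsample it twice with probability $s$, where $s^2>\alpha_2$. Put $D_+=(\sqrt a-\sqrt b)^2/2$. If*
$$(2s-s^2)D_+>1\quad\text{and}\quad s^2\frac{a+b}2+s(1-s)D_+>1,$$
*then whp the communities can be recovered exactly in polynomial time.*

Gaudio, Rácz and Sridhar [GRS] proved that recovery is impossible if either inequality is reversed. They attained this threshold by exhaustive search.

Section 8 shows that for $s^2<\alpha_k$, no test on the limiting neighborhood trees can have nonvanishing power and vanishing false-positive rate, even when the labels are revealed. This is evidence that $\alpha_k$ is the right constant for sparse graphs. We do not prove hardness for general algorithms.

### 1.2 Previous results

The table lists the best previous guarantees for exact matching at constant correlation.

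| Work | Model | Correlation | Degree $\lambda$ | Time |
|---|---|---|---|---|
| Mao, Rudelson, Tikhomirov [MRT] | $k=1$ | near 1 | $\le n^{c/\log\log n}$ | $n^{2+o(1)}$ |
| Mao, Wu, Xu, Yu [MWXY] | $k=1$ | $\rho^2>\alpha_1$ | all | $n^{C(\rho)}$ |
| Ding, Li [DL] | $k=1$ | any constant | $n^{\Omega(1)}$ | $n^{C}$, with $C$ depending on the parameters |
| Cheng, Wang, Ying [CWY] | $k=1$ | $\rho^2>\alpha_1$ | polylogarithmic | $n^{2+o(1)}$ |
| Yang, Shin, Chung [YSC] | $k\ge3$, labels known or exactly recoverable | near 1 | about $\log^{1.1}n$ to $n^{1/20}$ | $O(n^3\lambda)$ |
| Chai, Rácz [CR] | $k=2$, symmetric | $\rho^2>\alpha_1$ | $\Theta(\log n)$ | $n^{C(\rho)}$ |
| **Theorem 1** | any fixed $k$ | $\rho^2>\alpha_k$ | all | $n\lambda\,\mathrm{polylog}\,n$ |

Three things are new.

1. **Running time.** To our knowledge, no subquadratic seedless algorithm was known at any constant correlation below 1, even for sparse Erdős–Rényi graphs. For dense graphs such as $G(n,1/2)$, our time is $n^2\,\mathrm{polylog}\,n$, whereas the exponent in [MWXY] diverges at the threshold.
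2. **Correlation.** Chai and Rácz conjectured that no efficient algorithm matches two-community block models of logarithmic degree when $s^2<\alpha_1$. Theorem 1 disproves this for all positive $a\neq b$. Chen, Ding, Gong and Li [CDGL] had passed Otter's threshold by an unspecified small amount, for detection at constant degree. The corresponding conjecture for sparse Erdős–Rényi graphs (see [MWXY, DDL]) is unaffected.
3. **Community recovery.** Theorem 2 includes the region where exact matching is impossible. Finding an efficient algorithm there was posed as an open problem in [CR].

We do not treat growing $k$, which [YSC] allows, or approximate matching at degree $o(\log n)$, which [MWXY, CWY] cover. Our result is asymptotic, and $C_*$ diverges as $\rho^2\downarrow\alpha_k$.

### 1.3 Method

Each graph is split at random into three layers. In the first we count colored trees with only about $\sqrt{\log\log n}$ edges, so crude moment bounds suffice. In the second, one tensor product raises the signal-to-noise ratio to $\log^{10}n$. In the third, a majority vote lowers the false-positive rate to $n^{-5+o(1)}$.

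The two splittings are independent, so they do not respect $\pi$. However, a vertex that falls in the third layer of both graphs is untouched by all earlier computations. A search through pairs of neighbors matches most such vertices using $O(m\log n)$ tests. We make no claim about the other matches it produces. A bound that is uniform over all matchings lets us repair them.

Signed tree counts and their evaluation by color coding [AYZ] come from [MWXY], whose chandeliers our tensor products resemble. Counting label-decorated trees is suggested in [CDGL]. The search is a form of percolation matching [YG], and the last refinement is in the spirit of [MRT].

## 2. Set-up

Rename the vertices of $B$ so that $\pi$ is the identity. The proof allows every unspecified choice of the algorithm to be arbitrary. A prime denotes the object built from $B$ in the same way as the unprimed object is built from $A$.

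Constants $c,C>0$ depend only on the fixed parameters and may change between occurrences. We write $|x|$ for the Euclidean norm and $\|Y\|_t=(\mathbb E|Y|^t)^{1/t}$. Let $\mathcal C_a=\sigma^{-1}(a)$ and $p_{uv}=p_{\sigma(u)\sigma(v)}$. Given the labels,
$$c_{uv}:=\operatorname{Cov}(A_{uv},B_{uv})\in[cq,q]\qquad(u\ne v).$$
Whp all degrees are $O(\lambda)$.

**Parameters.** Fix $\varepsilon\in(0,1/4)$ such that $\beta=(1-4\varepsilon)\rho$ satisfies $\beta^2>\alpha_k$. Put $\gamma=\frac14\log(\beta^2/\alpha_k)$ and
$$K=\lceil\sqrt{\log\log n}\rceil,\quad L=\lceil10K/\gamma\rceil,\quad J=\Big\lceil\frac{\log n}{\log\log n}\Big\rceil,\quad N=N_k(K),\quad D=N^L.$$
Then
$$\sqrt N\beta^K=e^{(2\gamma+o(1))K},\quad e^{\gamma KL}\ge\log^{10}n,\quad D=\log^{O(1)}n,\quad K^{O(K)}=\log^{o(1)}n.\tag{2}$$

**Layers.** Put each vertex of $A$ independently in $V$, $W$ or $U$, with probabilities $1-2\varepsilon,\varepsilon,\varepsilon$. Split $V$ uniformly at random into cells $V_1,\dots,V_L$, and $W$ into cells $W_1,\dots,W_J$. Regard $U$ as one cell. Do the same independently for $B$.

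Whp every intersection of a cell of $A$, a cell of $B$ and a community has $1+o(1)$ times its expected size. From Section 3 on, we condition on labels and cells with this property.

**Labels.** For $k\ge2$ we use a result of Yun and Proutiere [YP, Theorems 2 and 3]. In our model it says the following. If $q=o(1)$, an algorithm with $O(n\lambda\log n)$ operations whp misclassifies at most $ne^{-c\lambda}$ vertices of a single graph, up to renaming the communities.

- In the **sparse case**, $\lambda\le\log^2n$, apply it to $A-U$ and to $B-U'$. It makes at most $n^{1-c}$ errors.
- In the **dense case**, $\lambda>\log^2n$, apply it to copies of $A$ and $B$ in which each edge is kept with probability $\log^2n/\lambda$. It makes no errors.

We run Sections 3–5 for each of the $(k!)^2$ ways of naming the estimated communities, and analyze the run with the correct names. In the dense case this run whp coincides with the run on the true labels, so we analyze the latter. The sparse case is handled in Lemma 5; until then we use the true labels.

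**Two inequalities.** Suppose $Y_i$ are independent and centered, $\sum\mathbb EY_i^2\le v^2$, and $|Y_i|\le2v$. Integrating Bernstein's inequality gives
$$\Big\|\sum Y_i\Big\|_t\le Ctv\qquad(t\ge2).\tag{3}$$
If $Y$ is a sum of independent Bernoulli variables with $\mathbb EY\le v$, Bennett's inequality gives
$$\mathbb P(|Y-\mathbb EY|\ge t)\le2\exp\big(-\tfrac t2\log(1+t/v)\big).\tag{4}$$

## 3. First layer: small colored trees

Define $\xi_{uu}=0$ and, for $u\ne v$,
$$\xi_{uv}=\frac{A_{uv}-p_{uv}}{\sqrt{np_{uv}(1-p_{uv})}}.$$
These variables are centered, with $\mathbb E\xi_{uv}^2=1/n$, $\mathbb E\xi_{uv}\xi'_{uv}\ge\rho/n$ and $|\xi_{uv}|\le C/\sqrt\lambda\le1$.

Give each vertex a uniformly random tag in $[K+1]$, and repeat this $\lceil\log^2n\rceil$ times independently. For a set $S$ of $K+1$ vertices, count the repetitions in which its tags are all distinct. Let $\omega(S)$ be this count divided by twice its mean. The mean is at least $e^{-K-1}\log^2n\gg K\log n$. By Chernoff's inequality and a union bound, whp all weights $\omega(S),\omega'(S)$ lie in $[1/4,1]$. Condition on such weights.

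Let $H$ be one of the $N$ colored rooted trees with $K$ edges. Let $\mathrm{aut}(H)$ count its automorphisms that preserve the root and the colors. Let $\nu_H$ be the product of $\nu_{\mathrm{color}(i)}$ over its non-root vertices. For $z\in V\cap\mathcal C_1$ set
$$X_H(z)=\frac1{\sqrt{\mathrm{aut}(H)\,\nu_H}}\sum_\phi\omega(\operatorname{im}\phi)\prod_{ij\in E(H)}\xi_{\phi(i)\phi(j)}.$$
Here $\phi$ ranges over injections into $V$ that send the root to $z$ and each vertex of color $a$ into $\mathcal C_a$. Set $X_H(z)=0$ for all other $z$.

Let $X(z)=(X_H(z))_H\in\mathbb R^N$. Let $\bar X(z)$ be its projection onto the ball of radius $\Lambda=\log^{1/4}n$ about the origin.

For a fixed tree and a fixed assignment of tags, the sum over embeddings with distinct tags is computed for all $z$ at once by the color-coding dynamic program. Its states are a subtree and a set of tags. It uses at most $C^K$ entrywise vector operations and multiplications by the matrix $\xi$. This matrix is block-constant apart from $O(n\lambda)$ entries, so each multiplication costs $O(n\lambda)$. The total cost is $n\lambda\,\mathrm{polylog}\,n$.

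**Lemma 3.** *Whp $\sum_z\bar X(z)\bar X(z)^\top\preceq2nI$, the same holds for $\bar X'$, and for every $\ell\le L$,*
$$\sum_{z\in V_\ell\cap V'_\ell}\langle\bar X(z),\bar X'(z)\rangle\ge cnN\beta^K/L^2.$$

*Proof.* The edge products of two embeddings are orthogonal unless the embeddings have the same edge set. For a common root, this forces the trees to be equal and the embeddings to differ by an automorphism. We have $|V\cap\mathcal C_a|\le\nu_an$ and $|V\cap V'\cap\mathcal C_a|-K\ge(1-4\varepsilon)\nu_an$. Therefore $\mathbb EX(z)X(z)^\top\preceq I$ for all $z$, and
$$\mathbb EX_H(z)X'_H(z)\ge\beta^K/16\qquad(z\in V\cap V'\cap\mathcal C_1).$$

Now take four embeddings, each evaluated in either graph, whose union has $e$ edges. Their product has mean zero unless every edge is used at least twice. In that case $e\le2K$, and the mean has absolute value at most $n^{-e}$.

If all four have root $z$, their union is connected and has at most $e$ other vertices. There are at most $K^{O(K)}n^e$ such quadruples, and the normalizing factors contribute at most $C^K$. Hence
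$$\mathbb EX_H(z)^4\le K^{O(K)}.\tag{5}$$

Next consider the variance of $\sum_{z\in S}X_{H_1}(z)X_{H_2}(z)$ or of $\sum_{z\in S}X_{H_1}(z)X'_{H_2}(z)$, for a fixed set $S$. Expand it into covariances between two pairs of embeddings. A covariance vanishes unless every edge is used at least twice and the two pairs share an edge. The union is then connected, so there are at most $K^{O(K)}n^{e+1}$ quadruples. Each has covariance at most $n^{-e}+n^{-2K}\le 2n^{-e}$ in absolute value. The variance is therefore at most $K^{O(K)}n$.

By Chebyshev's inequality, whp each of the $O(N^2+NL)$ sums that we need is within $n^{2/3}$ of its mean. This proves the lemma with $X,X'$ in place of $\bar X,\bar X'$.

Projection shrinks each vector by a scalar, so it preserves the upper bounds. It changes $\langle X(z),X'(z)\rangle$ by at most $\Lambda^{-2}(|X(z)|^4+|X'(z)|^4)$. By (2), (5) and Markov's inequality, these changes sum to $o(n)$ whp. This is negligible because $N\beta^K/L^2\to\infty$. ∎

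## 4. Second layer: tensor amplification

For $w\in W\cap\mathcal C_1$ define
$$G_\ell(w)=\frac1{\sqrt2}\sum_{z\in V_\ell}\xi_{wz}\bar X(z),\qquad y_w=G_1(w)\otimes\cdots\otimes G_L(w)\in\mathbb R^D.$$
Set these vectors to zero for all other $w$. Let $F=W\cap W'\cap\mathcal C_1$.

**Lemma 4.** *Whp there is a number $\mu\ge\sqrt D\log^{10}n$, determined by $A[V]$ and $B[V']$, such that for each cell $S\in\{W_j,W'_j:j\le J\}$,*
$$\sum_{w\in S}\big(\langle y_w,y'_w\rangle-\mu\mathbf 1_F(w)\big)^2=o(\mu^2n/J).$$
*Moreover, whp the following hold, as do their primed versions:*
$$\sum_wy_wy_w^\top\preceq\frac n2I,\qquad\max_w|y_w|\le n^{o(1)},\qquad\max_j\Big|\sum_{w\in W_j}y_w\Big|\le n^{2/3}.$$

*Proof.* First condition only on $A[V]$, and assume the first bound of Lemma 3. Then $\mathbb EG_\ell G_\ell^\top\preceq I$ and $|\xi_{wz}||\bar X(z)|\le C\Lambda/\sqrt\lambda\le1$. Write $G_{\ell,T}$ for the part of the sum $G_\ell(w)$ over $z\in T$. By (3), for every fixed $T$ and $h\in\mathbb R^N$,
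$$\|\langle G_{\ell,T},h\rangle\|_t\le Ct|h|,\qquad\big\||G_{\ell,T}|\big\|_t\le Ct\sqrt N.\tag{6}$$
The second bound follows from the first by applying Minkowski's inequality to the sum of squared coordinates.

Taking $t=\lceil\log n\rceil$ shows that whp all $|G_\ell(w)|\le C\sqrt N\log n$. Thus $|y_w|\le(\log n)^{O(L)}=n^{o(1)}$.

The vectors $G_\ell(w)$ are independent over $\ell$ and $w$. So the $y_w$ are independent and centered, with $\mathbb Ey_wy_w^\top\preceq I$ and $\mathbb E|y_w|^4\le(CN^2)^L=\log^{O(1)}n$. Chebyshev's inequality gives the bound on the sums over $W_j$. Applied in Frobenius norm, it also shows that $\sum y_wy_w^\top$ is whp within $n^{2/3}$ of its mean. This proves the second assertion, since $|W|\le n/3$.

For the first assertion, condition instead on both $A[V]$ and $B[V']$, and assume Lemma 3. No pair containing a vertex of $F$ has been revealed in either graph. Fix $w\in F$ and let $Y_\ell=\langle G_\ell(w),G'_\ell(w)\rangle$. By Lemma 3 and (2),
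$$\mu_\ell:=\mathbb EY_\ell=\frac{\rho_{11}}{2n}\sum_{z\in V_\ell\cap V'_\ell}\langle\bar X(z),\bar X'(z)\rangle\ge\sqrt Ne^{\gamma K}.$$

Expand $Y_\ell$ as a double sum over $V_\ell\times V'_\ell$. The diagonal terms are independent, and each is bounded by $|\xi_{wz}||\bar X(z)|\le1$. Their second moments sum to at most $2N$. By (3), their centered sum has $t$-norm at most $Ct\sqrt N$.

The off-diagonal sum equals $4\,\mathbb E_T\langle G_{\ell,T},G'_{\ell,T^c}\rangle$, where $T$ is a uniformly random subset of $[n]$. For fixed $T$ the two vectors are independent. Using both bounds in (6), this sum has $t$-norm at most $Ct^2\sqrt N$. Consequently
$$\|Y_\ell/\mu_\ell-1\|_{4L}\le CL^2e^{-\gamma K}.$$

Put $\mu=\prod_\ell\mu_\ell$, which is at least $\sqrt D\log^{10}n$ by (2). We have $\langle y_w,y'_w\rangle=\prod_\ell Y_\ell$. The factors need not be independent, but expanding the product and applying Hölder's inequality gives
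$$\big\|\langle y_w,y'_w\rangle/\mu-1\big\|_4\le(1+CL^2e^{-\gamma K})^L-1=o(1).$$
These variables are independent over $w\in F$, and $\langle y_w,y'_w\rangle=0$ outside $F$. The sum of their squares over $S\cap F$ has mean $o(n/J)$ and variance $O(n)$. Chebyshev's inequality with deviation $n^{2/3}$, and a union bound over the $2J$ cells, finish the proof. ∎

Now center the features. For $w\in W_j\cap\mathcal C_1$, let $x_w$ be $y_w$ minus the average of $y$ over $W_j\cap\mathcal C_1$. Let $x_w=0$ otherwise. The algorithm performs all these computations with its estimated labels, at cost $n\lambda\,\mathrm{polylog}\,n$.

**Lemma 5.** *Whp the computed features satisfy the following, together with the primed versions of (P1) and (P3).*

- **(P1)** $\sum_wx_wx_w^\top\preceq nI$.
- **(P2)** $\sum_{w\in S}(\langle x_w,x'_w\rangle-\mu\mathbf 1_F(w))^2=o(\mu^2n/J)$ *for every $S\in\{W_j,W'_j:j\le J\}$.*
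- **(P3)** $\big|\sum_{w\in W_j}p_{a\sigma(w)}x_w\big|\le n^{-c}$ *for all $a$ and $j$.*

*Proof.* Call two families of vectors indexed by vertices *close* if all norms are at most $n^{o(1)}$ and the distances between corresponding vectors sum to at most $n^{1-c}$. If $x,x'$ are close to $y,y'$, then the sums in (P1) and (P2) differ from those in Lemma 4 by at most $n^{1-c+o(1)}$. Both properties follow.

With the true labels, the averages being subtracted have norm $O(Jn^{-1/3})$, so $x$ is close to $y$. The sum in (P3) is exactly zero. This settles the dense case.

In the sparse case, let $M$ be the set of mislabeled vertices, so $|M|\le n^{1-c}$. Let $\xi^*_{uv}$ be the larger of the values of $|\xi_{uv}|$ under the true and the estimated labels. Then $\xi^*_{uv}\le C(A_{uv}+q)/\sqrt\lambda$, so the row sums of $\xi^*$ are at most $C\log n$.

If the image of any one vertex of $H$ is prescribed, the sum of $\prod_{ij}\xi^*_{\phi(i)\phi(j)}$ over all maps $\phi$ is therefore at most $(C\log n)^K=n^{o(1)}$. Embeddings that avoid $M$ contribute equally under the two labelings. Hence the two versions of $X$ are close. So are those of $\bar X$, because projection is a contraction.

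The row-sum bound now shows that the two versions of $G_\ell$ are close and have norms at most $C\Lambda\log n$. Taking the tensor product multiplies distances by at most $(\log n)^{O(L)}=n^{o(1)}$, so the two versions of $y$ are close. In particular, the estimated version has sums of norm at most $n^{1-c}$ over each $W_j$, so centering preserves closeness.

Thus the computed $x$ is close to the true-label versions of both $y$ and $x$. The first fact gives (P1) and (P2). The second gives (P3), since $q\le\log^2n/n$. ∎

## 5. Third layer: a test and a search

For $u\in U$ set
$$g_j(u)=\lambda^{-1/2}\sum_{w\in W_j}A_{uw}x_w,\qquad g(u)=\sum_{j\le J}g_j(u),\qquad\tau=\sqrt D\log^6n.$$
A pair $(u,v)\in U\times U'$ **passes** if all three of the following hold:

1. $|g(u)|$ and $|g'(v)|$ are at most $\sqrt D\log n$.
2. $\langle g_j(u),g'(v)\rangle\ge\tau$ for at least half of the indices $j$.
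3. $\langle g(u),g'_j(v)\rangle\ge\tau$ for at least half of the indices $j$.

Computing all the vectors costs $O(n\lambda D)$. Each test then costs $O(JD)$. Let $O=U\cap U'$, so $|O|\sim\varepsilon^2n$.

**Lemma 6.** *Whp no pair $(u,v)$ with $u\ne v$ and $\{u,v\}\cap O\neq\emptyset$ passes, and $(u,u)$ passes for all but $o(n)$ vertices $u\in O$.*

*Proof.* Condition on $A-U$, $B-U'$ and the random choices made so far. This determines $x$, $x'$ and $\mu$; assume (P1)–(P3). No pair containing a vertex of $O$ has been revealed in either graph.

For $u\in O$, the vectors $g_1(u),\dots,g_J(u)$ are therefore independent. Their means have norm at most $n^{-c}$ by (P3). Their covariance matrices sum to at most $I$ by (P1). The same holds for $g'_1(u),\dots,g'_J(u)$.

*False pairs.* Let $u\in O$ and $v\in U'\setminus\{u\}$. Since $u\notin W'$, the vector $g'(v)$ uses no pair containing $u$. So we may also condition on $g'(v)$, and assume $|g'(v)|\le\sqrt D\log n$. By Markov's inequality for the square, each inequality in condition 2 holds with probability at most $2\log^{-10}n$. These events are independent, so the pair passes with probability at most
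$$2^J(2\log^{-10}n)^{J/2}\le n^{-5+o(1)}.$$
The case $v\in O$ is symmetric, using condition 3. Take a union bound over all pairs.

*True pairs.* Let $u\in O$. Condition 1 holds with probability $1-o(1)$, because $\mathbb E|g(u)|^2$ and $\mathbb E|g'(u)|^2$ are at most $D+1$.

Write $a_w=A_{uw}-p_{uw}$ and $b_w=B_{uw}-p_{uw}$. By (P3), up to an error of 2-norm $o(1)$,
$$\langle g_j(u),g'(u)\rangle=\frac1\lambda\sum_{w\in W_j}\sum_{z\in W'}a_wb_z\langle x_w,x'_z\rangle.$$
By (P2) and Cauchy–Schwarz, the diagonal part has mean
$$\frac1\lambda\sum_{w\in W_j}c_{uw}\langle x_w,x'_w\rangle\ge\frac q\lambda\Big(c\mu|W_j\cap F|-o(\mu n/J)\Big)\ge\frac{c\mu}J.$$
Its variance is at most
$$\frac q{\lambda^2}\sum_{w\in W_j}\langle x_w,x'_w\rangle^2=O\Big(\frac{\mu^2}{\lambda J}\Big)=o\Big(\frac{\mu^2}{J^2}\Big),$$
because $J=o(\lambda)$.

In the off-diagonal part, the term $(w,z)$ is orthogonal to every other term except $(z,w)$. By (P1), this part has second moment at most
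$$\frac{2q^2}{\lambda^2}\sum_{w,z}\langle x_w,x'_z\rangle^2\le2D.$$

Since $\mu/J\ge\sqrt D\log^9n$, each inequality in condition 2 fails with probability $o(1)$, uniformly in $j$ and $u$. The same holds for condition 3. By Markov's inequality applied to the number of failing indices, $(u,u)$ passes with probability $1-o(1)$. A second application bounds the number of failing vertices. ∎

**The search.** Keep each edge of $A[U]$ and of $B[U']$ independently with probability $\theta=\min(1,\sqrt{\log n/\lambda})$. Choose $\lceil\log n\rceil$ random vertices $u\in U$. For each, put all pairs $(u,v)$ with $v\in U'$ in a queue.

Process the queue until it is empty. If the current pair $(u,v)$ passes and both its vertices are unmatched, match them. Then add to the queue every pair consisting of a neighbor of $u$ and a neighbor of $v$ in the thinned graphs.

For a partial map $f$, write $\operatorname{Fix}f=\{u:f(u)=u\}$. These are the correctly matched vertices.

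**Lemma 7.** *Whp the search performs $O(n\lambda\log n)$ tests and returns a partial injection $f$ with $|\operatorname{Fix}f|\ge\varepsilon^2n/2$.*

*Proof.* Whp the thinned graphs have maximum degree $O(\sqrt{\lambda\log n})$. At most $n$ pairs are matched, which gives the bound on the number of tests. This bound holds for every naming of the communities.

Let $O^+$ be the set of $u\in O$ for which $(u,u)$ passes. It is determined without looking at any pair inside $O$. Given $O^+$, each pair inside it is an edge of both thinned graphs independently, with probability at least $c\theta^2q\ge c\log n/n$. So whp these common edges form a graph with a component of size $(1-o(1))|O^+|\ge\varepsilon^2n/2$. Whp this component contains a starting vertex.

By Lemma 6, a vertex of $O$, in either graph, can only be matched to itself. Hence every pair $(u,u)$ with $u\in O^+$ that enters the queue ends up matched. It follows that the whole component is matched correctly. ∎

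## 6. Completing the matching

For a partial map $f$ from the vertices of $A$ to those of $B$, define the score
$$Z_f(u,v)=\sum_{w\in\operatorname{dom}f}\big(A_{uw}B_{vf(w)}-p_{uw}p_{vf(w)}\big).$$

### 6.1 Estimating all scores quickly

Sample each $w\in\operatorname{dom}f$ with probability $\min(1,\log^2n/\lambda)$. For each sampled $w$, list the pairs $(u,v)$ with $A_{uw}B_{vf(w)}=1$. Count the occurrences of each pair and divide by the sampling probability.

The list has length $O(n\lambda\log^2n)$. Every true count is $O(\lambda)$, so Chernoff's inequality shows that all $n^2$ counts are estimated to within $O(\lambda/\sqrt{\log n})$. Given the degree bound, both statements hold with probability $1-O(n^{-2})$ for any $f$. We sample afresh each time scores are needed.

In the sparse case, the subtracted term is at most $nq^2=o(1)$, and we omit it. In the dense case, it depends only on the communities of $u$ and $v$. We compute its $k^2$ values to within $o(\lambda)$ from the recovered partitions and their empirical edge densities. This does not require naming the communities.

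Thus we obtain all scores to within $o(\lambda)$ in time $n\lambda\,\mathrm{polylog}\,n$. Unlisted pairs have nonpositive estimates and need not be examined.

### 6.2 From a positive fraction to almost all vertices

Put
$$\bar Z_f(u,v)=\mathbf 1\{u=v\}\sum_{w\in\operatorname{Fix}f\setminus\{u\}}c_{uw}.$$
We will use the fact that
$$\lambda\log(2/q)\gg\log n.\tag{7}$$
To see this, consider the cases $\lambda\le\sqrt n$ and $\lambda>\sqrt n$ separately.

**Lemma 8.** *Whp, uniformly over all partial injections $f$ and $\psi$,*
$$\sum_{u\in\operatorname{dom}\psi}\big|Z_f(u,\psi(u))-\bar Z_f(u,\psi(u))\big|=o(n\lambda).$$

*Proof.* For a fixed injective $f$ we have $\mathbb EZ_f(u,v)=\bar Z_f(u,v)+O(1)$. Indeed, the only exceptional terms have $w=u$, or $f(w)=v$, or $(w,f(w))=(v,u)$.

Split the domain of $\psi$ according to the sign of the summand. Then split each map into its fixed points and its other points. It now suffices to show that, for each fixed $t>0$, whp
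$$Y=\sum_{u\in\operatorname{dom}\psi}\ \sum_{w\in\operatorname{dom}f}A_{uw}B_{\psi(u)f(w)}$$
is within $tn\lambda$ of its mean whenever each of $f,\psi$ is either a restriction of the identity or has no fixed point.

Each term involves at most two vertex pairs, and each vertex pair is involved in at most four terms. So the terms can be split into seven classes of independent Bernoulli variables. Apply (4) to each class.

If both maps are restrictions of the identity, then $\mathbb EY\le n\lambda$. The failure probability is at most $14e^{-c_tn\lambda}$, and there are only $4^n$ such pairs of maps.

Otherwise, the two factors of a term involve the same vertex pair only if $\psi(u)=w$ and $f(w)=u$. This happens for at most $n$ terms, so
$$\mathbb EY\le n^2q^2+nq\le2qn\lambda.$$
The failure probability is at most $14e^{-c_tn\lambda\log(2/q)}$. By (7), this allows a union bound over all $e^{O(n\log n)}$ pairs of maps. ∎

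Among the outputs of the $(k!)^2$ searches, choose the map $f$ that maximizes the estimate of $\sum_{u\in\operatorname{dom}f}Z_f(u,f(u))$. By Lemma 8, this quantity lies between $cq|\operatorname{Fix}f|^2$ and $q|\operatorname{Fix}f|^2$, up to $o(n\lambda)$. By Lemma 7, the chosen map has at least $cn$ fixed points. Hence $\bar Z_f(u,u)\ge2\eta\lambda$ for all $u$, where $\eta>0$ is a constant determined by the fixed parameters.

Greedily choose a maximal matching $\psi$ among the pairs whose estimated score is at least $\eta\lambda$. By Lemma 8 applied to $(f,\psi)$, it has $o(n)$ false pairs. By Lemma 8 applied to $(f,\mathrm{id})$, all but $o(n)$ true pairs are eligible.

By maximality, each eligible true pair either belongs to $\psi$ or shares a vertex with a false pair of $\psi$. Thus $|\operatorname{Fix}\psi|=n-o(n)$. Extend $\psi$ arbitrarily to a map $f_0$ on $[n]$.

### 6.3 From almost all vertices to all

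For $\lceil\log_2n\rceil+1$ rounds, let $f_{i+1}(u)$ be a vertex $v$ that maximizes the estimate of $Z_{f_i}(u,v)$ among the listed pairs. Choose arbitrarily if no pair $(u,v)$ is listed. These maps need not be injective. Output the last one as $\hat\pi$.

**Lemma 9.** *There are constants $\kappa,\zeta>0$ such that whp:*

*(i) The set $E_*=\{u:Z_{\mathrm{id}}(u,u)<4\kappa\lambda\}$ has size at most $n^{1-c}$, and is empty under (1).*

*(ii) $Z_{\mathrm{id}}(u,v)\le\kappa\lambda$ for all $u\ne v$.*

*(iii) Every set of $t$ vertices with $1\le t\le\zeta n$ spans fewer than $\kappa\lambda t/6$ edges of $A$.*

*Proof.* (i) In the dense case $\mathbb EZ_{\mathrm{id}}(u,u)\ge c\lambda$. So (4) gives $\mathbb P(u\in E_*)\le2e^{-c\lambda}=o(1/n)$ for small $\kappa$.

In the sparse case, $Z_{\mathrm{id}}(u,u)$ is within $o(1)$ of $\sum_wA_{uw}B_{uw}$, whose mean is
$$d_u\sim n\sum_b\nu_br_{\sigma(u)b}\ge c\lambda.$$
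For $0<t<1$, this sum is at most $td_u$ with probability at most $\exp(-(1-t+t\log t)d_u)$. For a small fixed $t$, this bound is at most $n^{-c}$, and it is $o(1/n)$ under (1). Choose $\kappa$ accordingly and apply Markov's inequality.

(ii) The variables $A_{uw}B_{vw}$ with $w\notin\{u,v\}$ are independent, and their means sum to at most $q\lambda$. By (4) and (7), the failure probability for each pair is $n^{-\omega(1)}$.

(iii) A given set violates the bound with probability at most $(3et/(\kappa n))^{\kappa\lambda t/6}$. With $\zeta=(\kappa/(3e))^2$, the union bound is at most $\sum_{t\ge1}(e\zeta^{\kappa\lambda/12-1})^t=o(1)$. ∎

Let $E_i=\{u:f_i(u)\ne u\}$, and suppose $|E_i|=o(n)$. Call a vertex *exposed* if it has at least $\kappa\lambda$ neighbors in $E_i$ in the graph $A$.

At most $|E_i|/2$ vertices are exposed. Otherwise, take a set $T$ of $\lceil|E_i|/2\rceil$ exposed vertices. Then $E_i\cup T$ has at most $3|T|$ vertices and spans at least $\kappa\lambda|T|/2$ edges, contradicting (iii).

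If $u$ is not exposed, then for every $v$,
$$|Z_{f_i}(u,v)-Z_{\mathrm{id}}(u,v)|\le\kappa\lambda+q^2|E_i|=(\kappa+o(1))\lambda.$$
Suppose also that $u\notin E_*$. Then the estimated score of $(u,u)$ is at least $(3\kappa-o(1))\lambda$, while that of every other pair $(u,v)$ is at most $(2\kappa+o(1))\lambda$. Hence $f_{i+1}(u)=u$.

We conclude that $|E_{i+1}|\le|E_*|+|E_i|/2$. The final map therefore has at most $2|E_*|$ errors. Every step of the algorithm costs $n\lambda\,\mathrm{polylog}\,n$, so Lemma 9(i) completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

The 13-core of a graph is its largest subgraph of minimum degree at least 13. The estimator of [GRS, Theorem 1.1] succeeds under the two inequalities in Theorem 2. Its only inefficient step is an exhaustive search. They prove that whp this search returns the restriction of $\pi$ to the 13-core of the true intersection graph. It therefore suffices to compute that restriction in polynomial time.

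Here $\lambda=\Theta(\log n)$, and whp the following hold.

- **(A)** For all $u\ne v$, at most two vertices $w$ have $A_{uw}B_{vw}=1$. The union bound is $n^2(nq^2)^3=o(1)$.
- **(B)** For any fixed $c>0$, every set of $t$ vertices with $1\le t\le n^{1-c}$ spans fewer than $2t$ edges of $A$. The union bound is $\sum_{t\le n^{1-c}}(C\lambda^2t/n)^t=o(1)$.

Take the output of Theorem 1 and delete all pairs that share an image. This leaves a partial injection $f$ with $n-O(n^{1-c})$ fixed points. Its *common graph* joins $u,w\in\operatorname{dom}f$ when $A_{uw}B_{f(u)f(w)}=1$. Consider the 13-core of this graph.

The core has no wrongly matched vertex. By (A), each such vertex would have at least 11 wrongly matched neighbors in the core, contradicting (B).

The core also misses only $O(n^{1-c})$ vertices. To see this, start with $E_*\cup([n]\setminus\operatorname{Fix}f)$ and repeatedly add a vertex that has at least four $A$-neighbors in the current set. By (B), the process stops before the size doubles. The remaining vertices are fixed by $f$. They span a subgraph of the common graph with minimum degree at least $4\kappa\lambda-3\ge13$, so they lie in the core.

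Restrict $f$ to the core. Then repeatedly add any pair $(u,v)$ of unmatched vertices for which at least three matched vertices $w$ satisfy $A_{uw}B_{vf(w)}=1$. By (A), every added pair is correct.

At the end, each unmatched vertex of the true 13-core has at least 11 unmatched neighbors in that core. By (B), there is no such vertex. So $f$ is error-free and its domain contains the true 13-core. The 13-core of its common graph is therefore the required one. ∎

## 8. Local tests fail below $\alpha_k$

We adapt the argument of Ganassali, Massoulié and Semerjian [GMS] to labeled communities.

Fix positive numbers $d_{ab}$. In a Galton–Watson tree of type $a$, the root has Poisson$(d_{ab})$ children of each type $b$, and so on recursively. In a *correlated pair* of type $a$, the two roots have Poisson$(sd_{ab})$ common children of type $b$, each carrying a correlated pair. Each root also has Poisson$((1-s)d_{ab})$ further children of type $b$, carrying independent trees. At constant degree, this is the local limit around a true pair in the subsampling model.

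Let $P_h$ be the joint law of the two isomorphism classes, with types visible, truncated at depth $h$. Let $P_h^0$ be the product of its marginals.

**Proposition 10.** *If $s^2<\alpha_k$, there is a constant $C(k,s)$ such that $P_h(\mathcal E)^2\le C(k,s)P_h^0(\mathcal E)$ for every event $\mathcal E$, every depth $h$ and every choice of $(d_{ab})$.*

*Proof.* Let $T_h^a$ be the conditional expectation operator from $L^2$ functions of one tree to $L^2$ functions of the other, for root type $a$. We claim that it has an orthonormal eigenbasis indexed by the colored rooted trees $H$ of depth at most $h$, with eigenvalues $s^{|E(H)|}$. This is trivial for $h=0$.

For $h\ge1$, the subtrees at the children of a root form a Poisson process. Call its intensity $M$. For a finitely supported function $\varphi$ put
$$e_\varphi=e^{-\int\varphi\,dM}\prod_{\text{subtrees }t}(1+\varphi(t)).$$
The Poisson generating functional gives
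$$\mathbb E\,e_\varphi e_\psi=e^{\langle\varphi,\psi\rangle_M},\qquad\mathbb E\,e_\varphi e'_\psi=e^{s\langle\varphi,T\psi\rangle_M},\qquad T=\bigoplus_bT_{h-1}^b.$$

The $e_\varphi$ span a dense subspace. The first identity is the standard identification of the Poisson $L^2$ space with the symmetric Fock space over $L^2(M)$. The second says that $T_h^a$ acts as $(sT)^{\otimes j}$ on the $j$-th symmetric power.

The eigenvectors of $T_h^a$ are therefore indexed by finite multisets of eigenvectors of $T$, and its eigenvalues are the corresponding products of eigenvalues of $sT$. By induction, such a multiset is exactly a colored rooted tree of depth at most $h$. This proves the claim.

The second moment of $dP_h/dP_h^0$ under $P_h^0$ is the squared Hilbert–Schmidt norm of $T_h^a$. It is thus at most $\sum_{j\ge0}N_k(j)s^{2j}<\infty$. Cauchy–Schwarz completes the proof. ∎
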